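\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{conj}[prop]{Conjecture}
\theoremstyle{definition}
\newtheorem{rema}[prop]{Remark}
\newtheorem{exam}[prop]{Example}
\numberwithin{equation}{section}

\def\bP{{\mathbb P}}
\def\bQ{{\mathbb Q}}
\def\bF{{\mathbb F}}
\def\bL{{\mathbb L}}
\def\bG{{\mathbb G}}
\def\cX{{\mathcal X}}
\def\cO{{\mathcal O}}
\def\cK{{\mathcal K}}
\def\cM{{\mathcal M}}
\def\cP{{\mathcal P}}

\title[General sextic double solids]{Potential density on general sextic double solids\\ over global function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that rational points are potentially dense on general sextic double solids, over any global function field of large characteristic. The exponent of growth of these points is at least the one predicted by Batyrev and Manin.
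\end{abstract}

\maketitle

\section{Introduction}

A variety $X$ over a field $k$ satisfies {\em potential density} if $X(k')$ is Zariski dense for some finite extension $k'/k$. The main case is that of a global field, i.e., a number field or the function field of a curve over a finite field. The following is expected, cf.\ \cite{Harris-T,Campana,CT}:

\begin{conj}
\label{conj:main}
A smooth, separably rationally connected Fano variety over a global field satisfies potential density.
\end{conj}

For threefolds over number fields, this follows from unirationality, or from the elliptic fibrations of \cite{Harris-T,BT}, in all families but one. The exception consists of sextic double solids
$$
X=\{y^2=f(x_1,x_2,x_3,x_4)\}\subset\bP(1,1,1,1,3).
$$
The first smooth examples with potentially dense rational points were found by Cheltsov and Tschinkel \cite{CT}; they have codimension 3 in moduli. That construction starts from a curve of genus at most one on the branch surface $S=\{f=0\}$. A very general complex sextic has no such curve \cite{Xu}, so the general member calls for another method.

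We treat the general member over global function fields. The case of number fields remains open. Say that $X$ {\em contains a cone} if, over the algebraic closure, infinitely many lines of $X$ pass through one point. This happens only in codimension at least 16, see Remark~\ref{rema:cones}.

\begin{theo}
\label{thm:main}
There is an absolute constant $p_0$ with the following property. Let $K$ be a global function field of characteristic at least $p_0$, and $X$ a smooth sextic double solid over $K$ containing no cone. Then $X$ satisfies potential density.

More precisely, let $\mathsf H$ be an anticanonical height. There is a finite extension $K'/K$ such that
$$
\sum_{x\in U(K')}\mathsf H(x)^{-s}=\infty
$$
for every dense open $U\subset X_{K'}$ and every $s<1$.
\end{theo}

The exponent 1 is the one conjectured in \cite{BM}. The field $K'$ is a constant extension of an extension of degree at most two, and the latter is often unnecessary.

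\begin{exam}
Let $X$ be as in the theorem, but defined over a finite field. The proof gives $K'=\bF_q(t)$, for some $q$. Thus the rational curves defined over one fixed finite field are Zariski dense in $X$.
\end{exam}

Points over $\bF_q(B)$ are $\bF_q$-points on spaces of sections. Batyrev proposed to count them using the geometry of these spaces, see \cite{LT}. The Lang--Weil estimate does not suffice, since $q$ is fixed and the height grows. This difficulty has been overcome by the circle method, when the number of variables is at least quadratic in the degree \cite{HL}, and by the homological sieve, for certain del Pezzo surfaces \cite{DLTT,Tanimoto}. Sextic double solids are outside both settings. Moreover, they have index one, so that covers of lines and conics move in families at least as large as the families of interest.

Our proof uses neither a parametrization of $X$ nor irreducibility of the spaces of sections. In Sections~\ref{sect:curves} and~\ref{sect:large} we show that sections through many general points are very free, outside a locus whose codimension is linear in the height. This is modeled on characteristic zero results of \cite{LRT}, and on the dimension counts of \cite{LP}. In Section~\ref{sect:construct} we add to the space of sections a boundary of combs with small teeth. We prove that the cohomology relative to this boundary vanishes in a linear range, which is a cohomological form of Mori's bend-and-break. In Section~\ref{sect:sieve} we turn the vanishing into a sieve identity, and show that the identity forces many rational points.

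\

\noindent
{\bf Conventions.} We fix a sufficiently small absolute constant $\delta>0$, and put $r=\lceil 1/\delta\rceil$ and $b=4r$. Constants implied by $O(\cdot)$ are absolute and independent of $\delta$. The letter $C$ denotes constants which may depend on $X$ and on fixed choices, but not on heights or on $q$.

\section{Rational curves}
\label{sect:curves}

In this section, $\pi\colon X\to\bP^3$ is a smooth sextic double solid over an algebraically closed field. Degrees are taken with respect to $H=-K_X$. Lines and conics are rational curves of degree 1 and 2. A {\em chain} is a connected effective one-cycle with rational components. Recall that plane sections of $S$ are reduced, since the Gauss map of $S$ is finite.

\begin{rema}
\label{rema:cones}
Suppose that infinitely many lines pass through a point over $e=[1:0:0:0]$. If $e\notin S$, write $f=g_3^2+f_4x_1^2+f_5x_1+f_6$, with forms $f_j$ in $x_2,x_3,x_4$. The $f_j$ have a common factor, and smoothness of $S$ forces $f_4=f_5=0$. If $e\in S$, then $f$ is a square on every tangent line at $e$, and the tangent plane section consists of six lines through $e$. These two families depend on at most $3+20+28$ and $5+56+7$ parameters, out of $84$.
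\end{rema}

\begin{lemm}
\label{lemm:zero}
In characteristic zero:
\begin{enumerate}
\item a general hyperplane section of any irreducible surface in $X$ has geometric genus at least two;
\item a surface parametrizing a covering family of conics is not rational.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) The claim is clear for $\{y=0\}$ and for preimages of planes. For any other surface, let $\phi\colon Y\to X$ be a resolution on which the Gauss map of $\pi\phi$ is a morphism, given by a divisor $G$. Then $G$ is nef, and $G\cdot H>0$. The conormal subbundle $\cO(-G-H)\subset\phi^*\pi^*\Omega_{\bP^3}$ maps to $\phi^*\Omega_X$. Let $\Gamma$ be the divisor of zeros of this map, so that $\Gamma\le\phi^*\{y=0\}\sim 3H$.

The quotient of $\phi^*\Omega_X$ by $\cO(\Gamma-G-H)$ injects into $\Omega_Y$, so the class $\Gamma-G+K_Y$ is effective. Along $\Gamma$, the Gauss map agrees with that of $S$, so $G\cdot\Gamma=5H\cdot\Gamma$. Therefore
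$$
5H\cdot(G-K_Y)\le 5H\cdot\Gamma=G\cdot\Gamma\le 3G\cdot H.
$$
This gives $K_Y\cdot H>0$, and the claim follows by adjunction.

(2) A general member $R$ is immersed, with trivial normal bundle $N$. It is transversal to $\{y=0\}$ and avoids any given curve. If $\pi(R)$ is a line, this line is tangent to $S$ at two distinct points, each of which sweeps out $S$. Take a section of $K_S=\cO_S(2)$ vanishing at exactly one of them. Its trace is a nonzero regular 2-form on the parameter surface.

Otherwise $R$ is isomorphic to a plane conic, and we argue as in \cite{BS}. Quintics surject onto $H^0(R,\cO(5H))$. By the normal and Euler sequences, this space surjects onto $H^1(R,T_X(-H))$. Since $\Omega^2_X=T_X(-H)$, the map
$$
H^1(X,\Omega^2_X)\to H^1(R,N^\vee\otimes\Omega_R)\ne 0
$$
is surjective. Hence the Abel--Jacobi map of the family is not constant.
\end{proof}

\begin{lemm}
\label{lemm:transfer}
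There is an absolute constant $p_0>5$ such that the following holds in characteristic at least $p_0$. Consider maps $\phi\colon\bP^1\to X$ of degree $a_0\le b$, and distinct points $s_1,\dots,s_n\in\bP^1$, with $n\le r$.
\begin{enumerate}
\item If $n\ge1$ and $(\phi(s_i))$ lies outside a proper closed subset of $X^n$, then all summands of $\phi^*T_X$ have degree at least $n-1$. If moreover $n\ge2$, then $\phi$ does not lift to the universal family of conics.
\item Let $\Phi$ be an irreducible family of such maps, which sweeps out a surface $Y$ and joins two general points of $Y$. If evaluation at the $s_i$ dominates $Y^n$, then $\dim\Phi\le a_0+2-(n-1)/2$.
\item $X$ contains a very free rational curve.
\end{enumerate}
\end{lemm}

\begin{proof}
In (2), the degree of $Y$ is bounded, as two general points lie on an irreducible curve of degree at most $b$. Thus (1) and (2) are constructible conditions on $f$, over $\mathbb Z[1/2]$, and (3) is open. So it suffices to work in characteristic zero, where (3) is in \cite{Kollar}.

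The first claim of (1) follows from generic smoothness, and the second from Lemma~\ref{lemm:zero}(2). In (2), pass to a resolution of $Y$, which is rational. A general member $R$ of $\Phi$ is free there, so
$$
\dim\Phi\le a_0+2-(K_Y+H)\cdot R.
$$
By Lemma~\ref{lemm:zero}(1), $|K_Y+H|$ contains a pencil. It gives a function on $\bP^1$ of degree at most $(K_Y+H)\cdot R$, with general values at the $s_i$. Such a function has degree at least $(n-1)/2$.
\end{proof}

From now on the characteristic is at least $p_0$, and $X$ contains no cone. Let $\Sigma\subsetneq X$ be the closed subset of (1) for $n=1$, enlarged so as to be a preimage from $\bP^3$. We use the same letter for its image. Rational curves of degree at most $b$ not contained in $\Sigma$ are free. In particular, all lines lie in $\Sigma$. Only finitely many lines and free conics pass through any point $v\in X$, and the free cubics through $v$ move in dimension at most one. Hence, for all $a\ge1$,
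\begin{equation}
\label{eqn:chain}
\dim\{p\notin\Sigma: p \text{ and } v \text{ lie on a chain of degree } a\}\le a-1,
\end{equation}
and this set is empty for $a=1$.

Fix distinct $s_1,\dots,s_r\in\mathbb A^1$. A {\em cluster} consists of a map $\phi\colon\bP^1\to X$ of degree $a_0\ge0$, and points $p_1,\dots,p_r\in X$. For each $i$, either $p_i=\phi(s_i)$ and $a_i=0$, or we are given a chain of degree $a_i\ge1$ through $p_i$ and $\phi(s_i)$. The degree of the cluster is $a=\sum_{i\ge0}a_i$, and $t$ denotes the number of chains.

\begin{lemm}
\label{lemm:cluster}
Consider a cluster of degree $a\le b$.
\begin{enumerate}
\item If $(p_i)$ is general in $X^r$, then $a\ge 3r-3+t/2$.
\item If $\phi$ maps to an irreducible surface $Y$ and $(p_i)$ is general in $Y^r$, then $a\ge 3r/2-3$. If $Y\not\subset\Sigma$, then $a\ge 5r/2-3$.
\end{enumerate}
\end{lemm}

\begin{proof}
Take an irreducible family of clusters dominating $X^r$, respectively $Y^r$. Let $\Phi$ be the family of the maps $\phi$, and $e$ the dimension of its image under evaluation at the $s_i$. There are three cases.
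\begin{itemize}
\item[(a)] $\Phi$ sweeps out $X$. Then $e\le a_0+3$.
\item[(b)] $\Phi$ is as in Lemma~\ref{lemm:transfer}(2). Then $e\le a_0+2$.
\item[(c)] Otherwise, the maps are constant or their images move in dimension at most one. Then $e\le\min(r+1,2a_0+2)\le a_0+r/2+2$.
\end{itemize}
In (1), we have $3r\le e+a-a_0-t$ by \eqref{eqn:chain}. This settles (a), and also (b) and (c), where $t=r$. In (2), we have $2r\le e+a-a_0$, since a chain of degree one through a given point has finitely many positions. This gives the first claim. If $Y\not\subset\Sigma$, then $2r\le e+a-a_0-t$. In case (b), we apply Lemma~\ref{lemm:transfer}(2) with $n=r-t$. In case (c), we have $t\ge r-1$.
\end{proof}

\section{Large families}
\label{sect:large}

Let $K=\bF_q(B)$, and let $X$ be as in Theorem~\ref{thm:main}. Choose a point of $\bP^3(K)$ at which $f$, made primitive, is a unit at all places of bad reduction. Adjoin the square root of this value. We may then assume that $X$ has a model
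$$
\cX=\{y^2=f(x)\}\to B,
$$
where $f$ has coefficients in $H^0(B,\cM^2)$, and that some section has $y\ne0$ on the set $B_0$ of points with singular fiber. From now on we only extend constants. Let $g$ be the genus of $B$. Spread $\Sigma$ out over a dense open $B^\circ\subset B$ whose fibers are smooth and contain no cone. Geometric statements are made over $\bar\bF_q$.

A {\em quasi-section} of degree $E$ is a triple $(L,x,y)$, with
$$
L\in\mathrm{Pic}^E(B),\quad 0\ne x\in H^0(L)^4,\quad y\in H^0(L^3\otimes\cM),\quad y^2=f(x).
$$
Quasi-sections form a scheme $Q_E$, projective over $\mathrm{Pic}^E(B)$. Common zeros of the coordinates of $x$ are {\em base points}. Removing them gives a section $x'$, the {\em handle}; its degree $h\le E$ is its height. If $x$ is a limit of sections, a base point $z\in B^\circ$ of multiplicity $a$ gives a chain of degree $a$ in $\cX_z$ through $x'(z)$. This chain contains the limit of the values at $z$.

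For a section $x$ of height $h$, put $T_x=(x^*\Omega_{\cX/B})^\vee$. Its degree differs from $h$ by at most $C$. Fix an absolute constant $c$ such that $T_X(cH)$ is globally generated. Let $\cP\subset\cX\times\bP^N$ be the resulting closure of the bundle of rank one quotients of $T_X$, and $\xi$ the pullback of $\cO_{\bP^N}(1)$. Let $\rho(x)$ be the least degree of $\xi$ on a lift of $x$ to $\cP$. The least degree of a quotient line bundle of $T_x$ is $\rho(x)-ch$, up to $C$. By Serre duality,
\begin{equation}
\label{eqn:free}
H^1(B,T_x(-F))=0\quad\text{if}\quad\deg F\le\rho(x)-ch-C.
\end{equation}

Let $V$ be an irreducible family of sections of height $h$. Evaluate it at more and more general points of $B$. The increments in the dimension of the image do not increase. Let $m_j$ be the number of increments equal to $j$, so that
$$
\dim V=3m_3+2m_2+m_1.
$$

\begin{prop}
\label{prop:large}
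Put $u=\max(h-\dim V,0)$.
\begin{enumerate}
\item We have $h\ge(3/2-3\delta)m_2+m_1/2-C$.
\item If $m_3\ge1$, then $\dim V\le(1+2\delta)h+C$.
\item If $m_3\ge 3u+C$, then a general $x\in V$ satisfies
$$
\rho(x)\ge(c+1/3)h-O(u+\delta h)-C.
$$
\end{enumerate}
\end{prop}

\begin{proof}
Equip the general members of $V$ with lifts computing $\rho$. We degenerate them as pointed stable maps to $\cP$.

Fix general values at $m_3$ general points. If $m_2>0$, a component of the resulting family sweeps out a family of surfaces $Y\to B$, and passes through $m_2$ general points of $Y$. Fix these as well. If $m_1>0$, we obtain a family of dimension $m_1$ sweeping out a family of curves $\Gamma\to B$. General fibers of $Y$ and $\Gamma$ are irreducible.

On the closure of the last family in $Q_h$, a base point at a general $w\in B$ is forced by two linear equations. Impose $\lfloor (m_1-g)/2\rfloor$ such base points. Each gives a vertical component covering $\Gamma_w$. Put $\gamma=\min(\deg\Gamma_w,3)$, or $\gamma=3$ if $m_1\le g+1$. Lower bounds for vertical degrees over given points persist under further specialization.

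Next, let the $m_2$ points collide in groups of $r$, over distinct general points $w$. In a local coordinate, a group has positions $w+\varepsilon s_i$, up to higher order in $\varepsilon\to0$, and its values tend to general points of $Y_w$. The limit has a component with coordinate $s$, and rational trees joining $s_i$ to the marked points. This is a cluster in $Y_w$. Finally, let the first $m_3$ points collide in the same way. This gives $n=\lfloor m_3/r\rfloor$ clusters through general points of the fibers of $\cX$. Let $t_j$ be the number of chains in the $j$-th of them, or $t_j=r$ if its degree exceeds $b$. By Lemma~\ref{lemm:cluster},
$$
h\ge\frac{\gamma}{2}m_1+\Big(\lambda-\frac3r\Big)m_2+\sum_{j=1}^n\Big(3r-3+\frac{t_j}2\Big)-C,
$$
with $\gamma\ge1$ and $\lambda=3/2$. This proves (1).

If $m_3\ge1$, then $Y$ and $\Gamma$ are not contained in $\Sigma$. So $\gamma\ge2$ and we may take $\lambda=5/2$. We obtain (2), and also
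\begin{equation}
\label{eqn:excess}
\frac12\sum t_j+\Big(\frac12-\frac3r\Big)m_2+\Big(\frac\gamma2-1\Big)m_1\le u+3n+C.
\end{equation}
Suppose that $\gamma=2$. Then the members of $V$ lift to the universal family of conics, and so do their limits, after compactifying that family. Lemma~\ref{lemm:transfer}(1) gives $t_j\ge r-1$ for all $j$, and \eqref{eqn:excess} gives $m_3<3u+C$. Thus $\gamma=3$ in (3). Hence $\sum t_j$, $m_2$ and $m_1$ are at most $O(u+\delta h)+C$.

If $t_j<r$, then in the $j$-th cluster all summands of $\phi^*T_X$ have degree at least $r-1-t_j$. So $\xi$ has degree at least $(3c+1)(r-1-t_j)$ on any lift of $\phi$. Since $\xi$ is nef, $\rho(x)\ge(3c+1)\sum(r-1-t_j)$, which gives (3).
\end{proof}

Fix a point $z_0\in B^\circ$, to be specified in Section~\ref{sect:construct}. For $x\in Q_E$ with $y\ne0$, let $P$ be the part of $\mathrm{div}(y)$ supported on the base points, $B_0$ and $z_0$. Call $x$ {\em tame} if
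$$
y\neq0,\qquad\rho(x')\ge(c+0.32)E,\qquad\deg P\le E/20.
$$
Under specialization, $\rho(x')$ can only drop and $\deg P$ can only grow, so tameness is open. The total multiplicity of the base points of a tame $x$ is at most $E/60$. Below, $E$ is sufficiently large.

\begin{lemm}
\label{lemm:tame}
Let $V$ be an irreducible family of sections of height $h\le E$, with $\dim V\ge(1-30\delta)E$ and $m_3\ge E/10$. Then every $x\in Q_E$ whose handle is general in $V$ is tame.
\end{lemm}

\begin{proof}
Proposition~\ref{prop:large} gives $E-h=O(\delta E)$ and the bound for $\rho$. Suppose that $\deg P>E/20$. Then the coordinate $y'$ of the handle vanishes on a divisor $F$ of degree $\lfloor E/25\rfloor$, supported on $O(\delta E)$ points. Fixing $F$ leaves a family of dimension $E-O(\delta E)$. Its tangent vectors are sections of a sheaf $T'$, with $T_{x'}(-F)\subset T'\subset T_{x'}$, of colength at least $\deg F-C$ in $T_{x'}$. By \eqref{eqn:free}, $H^1(T')=0$. So $h^0(T')\le E-E/25+C$, a contradiction.
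\end{proof}

Put $m=\lfloor 3E/10\rfloor$, and choose general points $z_1,\dots,z_m\in B^\circ$. Consider the closure in $Q_E\times(\bP^3)^m$ of the graph of evaluation of sections at the $z_i$. We write its points as $(x,p_1,\dots,p_m)$.

\begin{prop}
\label{prop:codim}
Let $Z$ be an irreducible subvariety of this closure, with $\dim Z\ge(1-\delta)E$. If its image in $(\bP^3)^m$ has codimension at most $\delta E$, then a general point of $Z$ is tame.
\end{prop}

\begin{proof}
Let $V$ be the family of handles of general points of $Z$, of height $h=E-a$. At most $\delta E$ of the $p_i$ lie in $\Sigma$. Let $I$ be the set of $i$ such that $p_i\notin\Sigma$ and $z_i$ is a base point, of multiplicity $a_i$. Given the handle, such a $p_i$ moves in dimension at most $\min(a_i-1,3)\le 3a_i/4$, by \eqref{eqn:chain}.

Suppose that $m_3\ge1$. A simple base point in $B^\circ$ gives a line, so it lies in the finite set $x'^{-1}(\Sigma)$. Thus
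$$
\dim Z\le\dim V+3a/4+3\delta E.
$$
With Proposition~\ref{prop:large}(2), this gives $a\le25\delta E$ and $\dim V\ge(1-25\delta)E$. At the $z_i$ which are not base points, $p_i$ is the value of $x'$. Hence $m_3\ge m-26\delta E$, and Lemma~\ref{lemm:tame} applies.

Suppose that $m_3=0$. Then $|I|\ge m-2\delta E$. The values of $x'$ at the points of $I$ move in dimension at most $|I|+m_2$, so that
$$
3|I|-\delta E\le|I|+m_2+\sum_{i\in I}(a_i-1)\le m_2+a.
$$
Thus $h-m_2\le E/10+O(\delta E)$. Proposition~\ref{prop:large}(1) gives $\dim V\le 2h-m_2+O(\delta E)$. Therefore
$$
\dim Z\le\dim V+a-|I|+3\delta E\le 4E/5+O(\delta E),
$$
a contradiction.
\end{proof}

\section{The construction}
\label{sect:construct}

We now build the space of combs. The neighborhood of a base point is described by a variant of Drinfeld's finite-dimensional models of arc spaces \cite{Drinfeld}.

Let $F$ be an effective divisor on $B$. Let $\bL_{d,F}$ be the scheme of pairs $(P,x)$, where $P$ is an effective divisor of degree $d$, and $x\in H^0(\cO_{3P+F})^4$ is such that $f(x)$ cuts out the subscheme $2P$. Let $\bL^\circ_{d,F}$ be the locus without base points. The units of $\cO_{3P+F}$ act by scaling $x$, and all constructions below are equivariant. Forgetting $F$ is a smooth map. By Hensel's lemma, $\bL_{d,F}$ is \'etale locally a product of such models, one for each point of $P+F$; we call these the {\em local factors}.

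\begin{lemm}
\label{lemm:smooth}
Let $x\in Q_E$ be tame. Let $F$ be supported on its base points, $B_0$ and $z_0$, with $\deg F\le E/10$. Restriction to $3P+F$ defines a smooth map from a neighborhood of $x$ to $\bL_{d,F}$, after passing to the smooth cover which singles out $P$ and trivializes $L$ on $3P+F$.
\end{lemm}

\begin{proof}
We check the infinitesimal lifting criterion. Away from $P+F$, the section lies in the smooth locus of $\cX\to B$, so it lifts locally. Near $P+F$, any extension of the prescribed jet works, since $f(x)$ is then a unit times the square of an equation of $P$. The local lifts form a torsor under a coherent sheaf. This sheaf receives a generically bijective map from $T_{x'}(-3P-F)$. So its $H^1$ vanishes, by \eqref{eqn:free}.
\end{proof}

For $z\in B^\circ$, let $\bG_{d,z}\subset\bL_{d,z}\times\bP^3$ be the closure of the graph of $p=[x(z)]$ over $\bL^\circ_{d,z}$, with $P$ supported on $B^\circ$. Let $T\subset\bG_{d,z}$ be the part of the Cartier divisor $\{x(z)=0\}$ where $p\notin\Sigma$.

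\begin{lemm}
\label{lemm:generic}
At a generic point of $T$, the only base point is $z$, its multiplicity is $a\in\{2,3,4\}$, and $P$ has multiplicity $3a$ at $z$. The jet of $x'$ at $z$ is generic.
\end{lemm}

\begin{proof}
The other local factors are generic, so we may assume that $P=dz$ at this point. Then $f(x')$ vanishes to order $2e$, where $e=d-3a$. With $n=3d+1$, the model $\bL^\circ_{d,z}$ has dimension $4n-d$. The pairs with given $a$ and $e$ form an irreducible family of dimension $4(n-a)-2e$, if $e=0$, and a family of at most this dimension in general. This is smaller by $a+e$. By \eqref{eqn:chain}, $a\ge2$ and $p$ adds at most $\min(a-1,3)$ parameters. For a divisor, we need $e=0$, $a\le4$, and no condition on the jet.
\end{proof}

Let $z$ vary, and take $d=3a$. The components of $T$ with multiplicity $a$ define finitely many divisorial valuations, on the normalization of the total space. Their restrictions to the function field of $\bL^\circ_{3a,0}$ are nontrivial, hence divisorial. Blow up their centers repeatedly, normalize, and remove a closed subset. We obtain a smooth variety
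$$
\tilde\bL_a=\bL^\circ_{3a,0}\sqcup Y_a\longrightarrow\bL_{3a,0},
$$
where $Y_a$ is a smooth divisor whose components are these valuations.

Let $J_a$ be the space of jets of length $8a$ of sections of $B^\circ\times\bP^3$. By Lemma~\ref{lemm:generic}, each component of $Y_a$ dominates $J_a$, and its image in $\bL_{3a,0}$ has codimension $a-1$ in the closure of $\bL^\circ_{3a,0}$. Shrink $Y_a$ so that its image is the full stratum over a dense open $J_a^\circ\subset J_a$, and so that:
\begin{itemize}
\item $Y_a$ is flat over this stratum, with fibers of pure dimension $a-2$;
\item the irreducible components of the geometric fibers are parametrized by a finite \'etale cover $Z_a\to J_a^\circ$.
\end{itemize}

A {\em comb} is a quasi-section, or a point of a local model, together with a lift to some $Y_a$ of the local factor at each base point. These lifts are its {\em teeth}. Near a comb, the space of combs is by definition the pullback of a product of varieties $\tilde\bL_a$, one for each tooth. A point of $\tilde\bL_a$ has either no base point or exactly one tooth. So these charts glue to a separated algebraic space. Its formation commutes with restriction to local models, and with the decomposition into local factors.

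Let $\tilde\bG_{d,z}$ be the closure of the same graph in the space of combs times $\bP^3$. Let $\psi\colon\tilde\bG_{d,z}\to\bG_{d,z}$ be the projection. In every space of combs, $j$ denotes the inclusion of the locus without teeth.

\begin{lemm}
\label{lemm:stalk}
For general $z$ and all $d$, the sheaf $\psi_*j_!\bQ_\ell$ vanishes on $T$.
\end{lemm}

\begin{proof}
By construction, $\psi$ is proper over the generic points of $T$. This holds for generic $z$, hence for general $z$; by Lemma~\ref{lemm:generic}, only three values of $d$ have to be considered. So the stalks vanish at these points. Now take any point of $T$. A germ of a section is constant on the base point free part of each branch of $\bG_{d,z}$. Each branch meets $T$ in codimension one, so this constant is zero.
\end{proof}

We use smoothing of combs in the usual sense, see \cite[II.7, IV.6]{Kollar} and \cite{HT-wa}. Attach many very free vertical curves to a section with $y\ne0$ on $B_0$. Smoothing gives sections with the same property, and with $H^1(T_x(-F))=0$ for divisors $F$ of arbitrarily large degree. A given jet can be kept fixed in this process. In particular, there is such a section whose jet $j_0$ of length $32$ at some point $z_0$ lies over all the $J_a^\circ$. Extend constants so that all data are defined over $\bF_q$, and the fibers of the $Z_a$ over $j_0$ split.

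For $h$ at least some $h_0$, let $M_h$ be the space of sections $x$ of height $h$ with jet $j_0$ at $z_0$, with $y\ne0$ on $B_0$, and with
$$
H^1(B,T_x(-\lfloor h/5\rfloor z_0))=0.
$$
Put $M_h=\emptyset$ for $h<h_0$. Then $M_h$ is smooth, of pure dimension $D(h)=h+\mathrm{const}$. It is nonempty for infinitely many $h$. Indeed, smoothing gives families with bounded $u$ and unbounded $m_3$, and Proposition~\ref{prop:large}(3) applies.

Let $N$ be the space of tame combs of degree $E$, with at most
$$
\nu=\lfloor\delta E/10\rfloor
$$
teeth, none at $z_0$, and with handle in some $M_h$. For tame combs, the condition on $H^1$ is automatic, and the other conditions are local. By Lemma~\ref{lemm:smooth}, $N$ is smooth of dimension $D=D(E)$. Its boundary is a normal crossings divisor, with one branch for each tooth.

\begin{theo}
\label{thm:vanish}
For large $E$, we have $H^i(N_{\bar\bF_q},j_!\bQ_\ell)=0$ for all $i<\nu$.
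\end{theo}

\begin{proof}
Write $\cK\ge n$ if a complex $\cK$ lies in perverse degrees at least $n$. We use the following consequences of \cite[4.1, 4.2]{BBD}. If $\cK\ge n$, then:
\begin{itemize}
\item[(a)] $R\psi_*\cK\ge n-d$, if the fibers of $\psi$ have dimension at most $d$;
\item[(b)] the cohomology of $\cK$ with supports in a closed subset of dimension $d$ vanishes in degrees less than $n-d$;
\item[(c)] if the space is projective over a base of dimension $d$, and $T$ is the zero locus of a section of a relatively ample line bundle, then $\cK|_T\ge n-1$, and restriction to $T$ is injective in degrees less than $n-d$.
\end{itemize}

Let $\tilde N\subset N\times(\bP^3)^m$ and $\tilde Q\subset Q_E\times(\bP^3)^m$ be the closures of the graph of evaluation at the $z_i$, over the interior of $N$. Since $\tilde N\to N$ is proper, we may replace $N$ by $\tilde N$. Its boundary is a Cartier divisor, so $j_!\bQ_\ell\ge D$.

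{\em Step 1: removing special values.}
Let $W\subset(\bP^3)^m$ be the union of the following closed sets:
\begin{itemize}
\item the images of those components of the non-tame locus of $\tilde Q$ which have dimension at least $(1-\delta)E$;
\item the set where fewer than $\nu$ coordinates lie outside $\Sigma$.
\end{itemize}
By Proposition~\ref{prop:codim}, $W$ has codimension at least $\delta E$. By \eqref{eqn:free}, evaluation at the $z_i$ is smooth on the handles of $N$. A comb has teeth at no more than $\nu$ of the $z_i$. So the preimage of $W$ in $\tilde N$ has dimension at most $D-\delta E+6\nu\le D-4\nu$. By (b), we may remove it.

The complement of $W$ is covered by the open sets on which $\nu$ given coordinates lie outside $\Sigma$. By Mayer--Vietoris, it suffices to prove the vanishing over every open $\Omega\subset(\bP^3)^m\setminus W$ on which, say, $p_1,\dots,p_\nu\notin\Sigma$. Restrict all spaces to $\Omega$.

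{\em Step 2: forcing base points.}
The fibers of $\psi\colon\tilde N\to\tilde Q$ have dimension at most $2\nu$, so
$$
\cK=R\psi_*j_!\bQ_\ell\ge D-2\nu.
$$
The space $\tilde Q$ is projective over $\mathrm{Pic}^E(B)\times\Omega$, which has dimension at most $9E/10+g$. The vector $x(z_i)$ lies on the line $p_i$. So its vanishing is a single equation, given by a section of a relatively ample line bundle. Let
$$
T=\{x(z_1)=\dots=x(z_\nu)=0\}\subset\tilde Q.
$$
By (c), $\cK|_T\ge D-3\nu$, and $H^i(\tilde Q,\cK)$ injects into $H^i(T,\cK)$ for $i<\nu$. The non-tame part of $T$ has dimension less than $(1-\delta)E$. By (b), removing it does not change the cohomology in these degrees.

{\em Step 3: stalks.}
It remains to show that the stalk of $\cK$ at a tame point of $T$ vanishes in degrees less than $\nu$. We may drop the bound on the number of teeth: this adds a locus of codimension greater than $\nu$, which does not affect these degrees, by (b). Apply Lemma~\ref{lemm:smooth}, with $F$ the sum of $B_0$, $32z_0$, and those $z_i$ which are base points. Near our point, $\psi$ is the pullback, under a smooth map, of a product of the corresponding maps for the local factors. By smooth base change and the K\"unneth formula, the stalk is a tensor product of local stalks. All of them lie in nonnegative degrees. By Lemma~\ref{lemm:stalk}, those at $z_1,\dots,z_\nu$ lie in positive degrees.
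\end{proof}

\section{The sieve}
\label{sect:sieve}

For $x\in M_h$, let $Y_{a,x}\to B\setminus\{z_0\}$ be the space of teeth of degree $a$ that can be attached to $x$. It is flat, of relative dimension $a-2$. Its irreducible components are indexed by the components of the pullback $Z_{a,x}$ of $Z_a$ under the jet map of $x$. Let $A(x)$ be the total number of these geometric components, for $a=2,3,4$. Then $A(x)\le A_0=\sum\deg Z_a$.

For $x\in M_h(\bF_q)$ and a closed point $z$ with $q_z$ elements in its residue field, let $n_{a,z}$ be the number of rational points in the fiber of $Y_{a,x}$ over $z$. Put
$$
\mathsf P_x(s)=\prod_{z\ne z_0}\Big(1-\sum_{a=2}^4\frac{(q_z-1)n_{a,z}}{q_z^{a}}\,s^{a\deg z}\Big),
$$
$$
\mathsf F_q(s)=\sum_h\sum_{x\in M_h(\bF_q)}q^{-D(h)}s^h\,\mathsf P_x(s)=\sum_E c_E(q)s^E.
$$
Let $S_n$ be the space of all combs of degree $E$ with $n$ teeth, none at $z_0$, and with handle in some $M_h$. It has dimension $D-n$, and
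\begin{equation}
\label{eqn:coef}
q^{D}c_E(q)=\sum_n\ \sum_{S_n(\bF_q)}\ \prod_{z}(1-q_z),
\end{equation}
where $z$ runs over the closed points carrying teeth.

\begin{theo}
\label{thm:sieve}
There are $C$, $E_0$ and $\eta>0$ such that $|c_E(q)|\le C^Eq^{-\eta E}$ for all $E\ge E_0$, over every finite extension of the field of constants.
\end{theo}

We first record the cancellation coming from the signs in \eqref{eqn:coef}.

\begin{lemm}
\label{lemm:sign}
Fix $x$ and a dense open subset of $B$. Let $U$ be the space of unordered sets of $l$ teeth of given degrees, over distinct points of this subset. Then $H^i_c(U,\mathrm{sgn})=0$ for $i>2\dim U-(l-A_0)/2$.
\end{lemm}

\begin{proof}
We use induction on $l$, and may assume that $l>A_0$. The space $U$ is open in a product of symmetric powers. The cohomology of this product, with coefficients in the sign sheaf, is a product of graded exterior powers. There are at most $A_0$ classes of top degree, and they cannot repeat. So it vanishes above degree $2\dim U-(l-A_0)$.

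Stratify the complement of $U$ by the number $l'\ge2$ of teeth which share their position with another tooth. The space of these $l'$ teeth loses at least $l'/2$ dimensions. Over it, the stratum is fibered in spaces like $U$, with $l-l'$ teeth. Its cohomology thus vanishes above degree
$$
2\dim U-l'-(l-l'-A_0)/2\le 2\dim U-(l-A_0)/2-1.
$$
The long exact sequence gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sieve}]
Let $\mathcal V$ be the permutation local system of the teeth on $S_n$. The product in \eqref{eqn:coef} is the alternating sum of the traces on the sheaves $\Lambda^l\mathcal V(-l)$. So the right side of \eqref{eqn:coef} is a signed sum of Frobenius eigenvalues. We bound the weights, and then the number, of those that remain after cancellation.

{\em Weights.}
Apply Lemma~\ref{lemm:sign} with the handle and $n-l$ teeth fixed. By Deligne's theorem \cite{Deligne}, the weights of $H^*_c(S_n,\Lambda^l\mathcal V(-l))$ are at most
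\begin{equation}
\label{eqn:weight}
2(D-n)-(l-A_0)/2+2l\le 2D-(n-A_0)/2.
\end{equation}
This disposes of the terms with $n>\nu$.

Let $n\le\nu$. Evaluation at $h/5-C$ points is smooth on $M_h$. So a subvariety of $M_h$ of dimension at least $(1-\delta)E$ has $m_3\ge E/10$. By Lemma~\ref{lemm:tame}, $\dim(S_n\setminus N)\le(1-\delta)E+3\nu$. This set contributes weights at most $2D-\nu$.

What remains is the trace on $H^*_c(N,Rj_*\bQ_\ell)$, since $R^lj_*\bQ_\ell=\Lambda^l\mathcal V(-l)$ on each stratum. By Theorem~\ref{thm:vanish} and Poincar\'e duality, this cohomology lies in degrees $i\le 2D-\nu$. In degree $i$, it is built from subquotients of the groups
$$
H^{i-l}_c(S_n\cap N,\Lambda^l\mathcal V(-l)),\qquad l\le n.
$$
For $n\le\nu/2$, their weights are at most $i+l\le 2D-\nu/2$. For $n>\nu/2$, we use \eqref{eqn:weight} and the bound for $S_n\setminus N$. Thus all weights are at most $2D-\nu/5$, for large $E$.

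{\em The number of eigenvalues.}
Consider an exponential sum on an affine variety, where the variety and the phase are given by at most $CE$ polynomials of bounded degree in at most $CE$ variables. By \cite{Katz}, the sum of its Betti numbers is at most $C^E$. It suffices to write \eqref{eqn:coef} as a combination of at most $C^E$ such sums, each divided by a power of $q$.

A function on $B\setminus\{z_0\}$ with a pole of order at most $CE$ has at most $CE$ coordinates. Multiplication is bilinear in these, and Hasse derivatives and jets at fixed points are linear. A line bundle is a multiple of $z_0$ twisted by a member of a fixed family. So sections, divisors, and congruences modulo divisors are described by equations of the required kind. The same holds for teeth over a divisor, after cutting each $Y_a$ into finitely many affine pieces. The auxiliary unknowns, namely representatives, quotients and inverses, range over affine spaces of constant dimension on each piece.

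Two ingredients remain. First, $H^1(T_x(-nz_0))=0$ if and only if the global sections of $T_x(-(n-2g-1)z_0)$ surject onto their jets of length $2g+1$ at $z_0$. In that case the lifts of a basis of these jets form an affine space of constant dimension, and we add them as unknowns. Second, let $G$ be the divisor of positions of the teeth. Then $\prod(1-q_z)=\mu(G)\cdot\#\cO_G^\times$, where $\mu$ is the M\"obius function. For a nontrivial additive character $\chi$, we have
$$
q^g\mu(G)=\sum_\omega\chi(\mathrm{Res}_{z_0}\omega),
$$
summed over those $\omega\in H^0(\Omega_B(G+z_0))$ which generate along $G$. This also discards nonreduced $G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For a geometric component $M$ of some $M_h$, let $A(M)$ be the generic value of $A(x)$. Since the $Z_a$ are finite \'etale, $A(x)\ge A(M)$ on all of $M$. Let $A$ be the least value taken by infinitely many components. Increase $h_0$ so that $A(x)\ge A$ for all $x$.

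Let $x\in M_h(\bF_q)$. All components of the curves $Z_{a,x}$ are defined over $\bF_q$, because the fibers over $z_0$ split. Their genera and numbers of punctures are at most $Ch$. The Lang--Weil and Weil estimates give
\begin{equation}
\label{eqn:weil}
\Big|\sum_{\deg z=n}\ \sum_a\frac{(q_z-1)n_{a,z}}{q_z^a}-\frac{A(x)}n\Big|\le Chq^{-n/2},
\end{equation}
and similarly for each $a$ separately. Each summand is at most $C/q_z$. Hence $|\mathsf P_x(s)|\le(1-|s|)^{-C}$ on the unit disc. For large $q$ and $0<s<1$, all Euler factors lie in $(0,1]$. Keeping those of degree at least $4\log h$, we obtain from \eqref{eqn:weil} that
\begin{equation}
\label{eqn:euler}
0\le\mathsf P_x(s)\le C(1-s)^A(\log h)^A,\qquad 0<s<1.
\end{equation}

Now let $q$ run through the sequence $q_0^{n!}$, where $\bF_{q_0}$ is the present field of constants. For fixed $h$, the contribution of $M_h$ to $\mathsf F_q(s)$ tends, by Lang--Weil, to
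$$
\sum_{M\subset M_h}s^h\prod_{i=1}^{A(M)}(1-s^{a_i}),
$$
where the $a_i$ are the degrees of the teeth in the components counted by $A(M)$. By Theorem~\ref{thm:sieve}, $\mathsf F_q$ is holomorphic on $|s|\le2$ for large $q$, and converges there uniformly to a polynomial $\mathsf F_\infty$.

We claim that, for all large $q$ in the sequence,
\begin{equation}
\label{eqn:diverge}
\sum_h q^{-h}(\log h)^A\,\#M_h(\bF_q)=\infty.
\end{equation}
Suppose that the sum converges for infinitely many $q$. For these, the series over $x$ defining $\mathsf F_q$ converges on the unit disc. By \eqref{eqn:euler}, $\mathsf F_q$ vanishes to order at least $A$ at $s=1$, and so does $\mathsf F_\infty$. On the other hand, all terms are nonnegative for $0<s<1$. Passing to the limit, we find that for every $h_1$,
$$
\mathsf F_\infty(s)\ge\sum_{h\le h_1}\ \sum_{M\subset M_h}s^h(1-s)^{A(M)}.
$$
Divide by $(1-s)^A$ and let $s\to1$. The left side stays bounded, independently of $h_1$. The right side tends to the number of components with $h\le h_1$ and $A(M)=A$, which is unbounded. This proves \eqref{eqn:diverge}.

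Finally, let $X'\subsetneq X$ be a closed subset. Choose a closed point $w\in B$ of degree $n=\lfloor h/6\rfloor$. For large $h$, evaluation at $w$ is smooth on $M_h$, with fibers of dimension $D(h)-3n$. These fibers are open subsets of varieties given by at most $Ch$ equations of bounded degree. By B\'ezout's theorem, each has at most $C^hq^{D(h)-3n}$ rational points. Points of $X'$ take at most $C'q^{2n}$ values at $w$, where only $C'$ depends on $X'$. Hence $X'$ contains at most $C'C^hq^{D(h)-n}$ points of $M_h(\bF_q)$. For $q$ large, independently of $X'$, they contribute a convergent part of \eqref{eqn:diverge}. Since $\mathsf H(x)$ is $q^h$ up to a bounded factor, the theorem follows, with $K'=\bF_q(B)$.
\end{proof}

\begin{thebibliography}{DLTT25}

\bibitem[BM90]{BM}
V.~Batyrev and Yu.~Manin.
Sur le nombre des points rationnels de hauteur born\'e des vari\'et\'es alg\'ebriques.
{\em Math. Ann.}, 286:27--43, 1990.

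\bibitem[BS08]{BS}
R.~Beheshti and J.~Starr.
Rational surfaces in index-one Fano hypersurfaces.
{\em J. Algebraic Geom.}, 17:255--274, 2008.

\bibitem[BBD82]{BBD}
A.~Beilinson, J.~Bernstein, and P.~Deligne.
Faisceaux pervers.
{\em Ast\'erisque}, 100, 1982.

\bibitem[BT99]{BT}
F.~Bogomolov and Yu.~Tschinkel.
On the density of rational points on elliptic fibrations.
{\em J. Reine Angew. Math.}, 511:87--93, 1999.

\bibitem[Cam04]{Campana}
F.~Campana.
Orbifolds, special varieties and classification theory.
{\em Ann. Inst. Fourier}, 54:499--630, 2004.

\bibitem[CT26]{CT}
I.~Cheltsov and Yu.~Tschinkel.
Potential density of rational points on sextic double solids, 2026.
{\tt arXiv:2610.07479}.

\bibitem[DLTT25]{DLTT}
R.~Das, B.~Lehmann, S.~Tanimoto, and P.~Tosteson.
Homological stability and Manin's conjecture for rational curves on quartic del Pezzo surfaces, 2025.
{\tt arXiv:2506.17071}.

\bibitem[Del80]{Deligne}
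P.~Deligne.
La conjecture de Weil. II.
{\em Publ. Math. IH\'ES}, 52:137--252, 1980.

\bibitem[Dri02]{Drinfeld}
V.~Drinfeld.
On the Grinberg--Kazhdan formal arc theorem, 2002.
{\tt arXiv:math/0203263}.

\bibitem[HaT00]{Harris-T}
J.~Harris and Yu.~Tschinkel.
Rational points on quartics.
{\em Duke Math. J.}, 104:477--500, 2000.

\bibitem[HL26]{HL}
M.~Hase-Liu.
Birch's theorem over function fields with quadratically many variables, 2026.
{\tt arXiv:2608.27285}.

\bibitem[HT06]{HT-wa}
B.~Hassett and Yu.~Tschinkel.
Weak approximation over function fields.
{\em Invent. Math.}, 163:171--190, 2006.

\bibitem[Kat01]{Katz}
N.~Katz.
Sums of Betti numbers in arbitrary characteristic.
{\em Finite Fields Appl.}, 7:29--44, 2001.

\bibitem[Kol96]{Kollar}
J.~Koll\'ar.
{\em Rational curves on algebraic varieties}.
Springer, 1996.

\bibitem[LRT23]{LRT}
B.~Lehmann, E.~Riedl, and S.~Tanimoto.
Non-free curves on Fano varieties, 2023.
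{\tt arXiv:2304.05438}.

\bibitem[LT26]{LT}
B.~Lehmann and S.~Tanimoto.
Geometric Manin's conjecture in characteristic $p$, 2026.
{\tt arXiv:2601.09227}.

\bibitem[LP23]{LP}
C.~Lian and R.~Pandharipande.
Enumerativity of virtual Tevelev degrees.
{\em Ann. Sc. Norm. Super. Pisa Cl. Sci.}, published online 2023.

\bibitem[Tan26]{Tanimoto}
S.~Tanimoto.
On Manin's conjecture for quartic del Pezzo fibrations, 2026.
{\tt arXiv:2608.28471}.

\bibitem[Xu94]{Xu}
G.~Xu.
Subvarieties of general hypersurfaces in projective space.
{\em J. Differential Geom.}, 39:139--172, 1994.

\end{thebibliography}

\end{document}
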